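# Optimal binary search trees: a quadratic barrier and a near-linear approximation scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** Knuth's O(n²) algorithm of 1971 is still the fastest known way to compute an optimal binary search tree. We give a near-linear-time reduction to this problem from Orthogonal Vectors, and more generally from the satisfying-pair problem for Boolean formulas. A truly subquadratic algorithm would therefore beat exhaustive search exponentially for satisfiability of subexponential-size formulas, and would imply major circuit lower bounds. This holds even when all searches are successful. We also show that the difficulty lies in numerical precision. For integer weights of total W, an optimal tree can be found in Õ(n+W) time. For any distribution, a tree within additive error ε can be found in Õ(n/ε) time.

## 1. Introduction

Given weights w₁,…,wₙ ≥ 0 on n ordered keys, let OPT(w) be the minimum of Σ wᵢ·depth(i) over all binary search trees, where the root has depth 1. *Knuth's model* also allows weights on the gaps between keys, which represent unsuccessful searches.

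This optimum is the benchmark for search under a distribution. Megow, Stein and Verschae [MSV] ask how much *information* about the distribution is needed to compete with it. We address the older companion question: how much *time* is needed when the distribution is known?

### Previous results

- Gilbert and Moore [GM] gave an O(n³) dynamic program. Knuth [Kn] achieved O(n²), and Yao [Y] explained the speedup through the quadrangle inequality.
- If only the gaps have weight, O(n log n) time suffices, by the Hu–Tucker algorithm [HT].
- Larmore [La] achieved O(n^{1.6}) time when all probabilities are Ω(1/n). For arbitrary probabilities he achieved additive error o(1) in O(n^{1.6}) time.
- Karpinski, Larmore and Rytter [KLR] gave subquadratic algorithms for frequencies that are not too small and for randomly permuted weights.

Whether the general problem has a truly subquadratic algorithm has remained open. To my knowledge, no conditional lower bound of the form n^{1+Ω(1)} was known.

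### New results

In *Formula-Pair* [AHVW, AB], we are given a De Morgan formula Φ with d leaves and two sets 𝒜, ℬ, each of m strings of length at most d. We must decide whether Φ(a,b)=1 for some a∈𝒜 and b∈ℬ. In *Orthogonal Vectors* (OV), the question is whether some a and b in {0,1}^d have disjoint supports.

**Theorem 1.** Let L = d+⌈log m⌉. In deterministic time m·poly(L), a Formula-Pair instance can be turned into positive integers w₁,…,wₙ and an integer K such that OPT(w) ≤ K if and only if a satisfying pair exists. Here n = O(mL²+L³), and the weights have O(L log L) bits.

For OV, n = O(mL+L³) and the weights have O(L) bits. In particular, they are polynomially bounded when d = O(log m).

**Corollary 2.** Suppose that, for some δ∈(0,1), OPT can be computed for n keys with b-bit weights in time n^{2−δ}·poly(b). Then:

1. Formula-Pair and OV can be solved in time m^{2−δ}·poly(d, log m).
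2. Satisfiability of formulas with N variables and size 2^{o(N)} can be decided in time 2^{(1−δ/2+o(1))N}.
3. E^NP does not have non-uniform formulas of size 2^{o(N)}.

Moreover, if for one fixed polynomial the time n²·poly(b)/log^c n is achievable for every c, then NTIME[2^{O(N)}] is not contained in non-uniform NC¹.

These are the barriers that Abboud, Hansen, Vassilevska Williams and Williams [AHVW] established for edit distance. They also apply in Knuth's model (give the gaps weight zero) and in the model of [MSV] (Section 2).

Theorem 1 is a reduction, so the resulting lower bound is conditional, and the generality of the starting problem matters. The 3SUM and APSP hypotheses were recently refuted [AV], and refutations of ETH, and hence of SETH, have been announced (see [MIT]). We use none of these hypotheses. To my knowledge, the conclusions of Corollary 2 remain open.

**Theorem 3.** In Knuth's model:

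1. For nonnegative integer weights of total W, an optimal tree can be computed in O((n+W) log³(n+W)) time.
2. For any probability distribution and ε∈(0,1), a tree of expected cost at most OPT+ε can be computed in O((n/ε) log⁴(n/ε)) time.

Thus the best static tree for a given access sequence, or for a given sample, can be found in near-linear time. Part 2 improves Larmore's O(n^{1.6}) bound for error o(1) to near-linear time. By Theorem 1, a truly subquadratic algorithm with only polylogarithmic dependence on 1/ε would have the consequences in Corollary 2. Theorem 3 is a short application of core-sparse Monge multiplication [GGK], and most of the paper is devoted to Theorem 1.

### Idea of the reduction

A binary tree is a tiling of [0,1) by dyadic intervals. We choose weights that force each tile to have one of at most two lengths. The displacement of the tiling from a nominal layout then behaves like a counter. Its high digits store a stack, its low digits store a register, and the depths of suitable keys read the register.

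The resulting machine can change its register only at convex cost, which reflects the quadrangle inequality. When it guesses a bit while retaining its state, it pays an unwanted term depending on both. We cancel these terms by running the same computation twice, with opposite orders on the states.

Sections 3 and 4 write the program. Sections 5–7 implement it by weights, and Section 8 proves Theorem 3.

Throughout, logarithms are binary, [M] = {0,…,M−1}, and ν(i) is the exponent of 2 in i.

## 2. Trees as tilings

Full binary trees with N leaves correspond bijectively to *tilings* 0 = x₀ < … < x_N = 1. In a tiling, tile k is [x_{k−1}, x_k), has length 2^{−d_k}, and starts at a multiple of its length. Here d_k is the number of proper ancestors of leaf k.

Key k is the internal node between leaves k and k+1. Its depth e_k is determined by x_k = (odd integer)/2^{e_k}. With gap weights q and key weights p, the cost in Knuth's model is

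$$\sum_{k=1}^{N}q_kd_k+\sum_{k=1}^{N-1}p_ke_k.\tag{1}$$

Light gaps can be replaced by keys.

**Lemma 4.** Suppose every gap weight is less than half of each adjacent key weight. Let w = (q₁,p₁,q₂,…,p_{N−1},q_N). Then OPT(w) equals Σq_k plus the minimum of (1).

*Proof.* Call the keys of w with weights q_k *light*. Suppose a light key g is not a leaf of an optimal tree. Let a and b be the distances from g down to its predecessor and successor, with value 0 if the corresponding subtree is empty. By symmetry assume a ≥ b, so a ≥ 1.

Move the predecessor h into the place of g, as in the usual deletion procedure, and reinsert g. Then h rises by a levels, g sinks by b+1 ≤ 2a levels, and no other key sinks. The cost strictly decreases, a contradiction.

So all light keys are leaves. Of two consecutive keys, one is an ancestor of the other. Hence every remaining key has two children, and the tree's cost is (1) plus Σq_k. Conversely, every full tree gives a search tree for w with this cost. ∎

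**The model of [MSV].** There, a search ends without a further query once only one candidate remains. Insert a key zᵢ of weight zero immediately before each key i. We claim that the optimum of this padded instance in their model is OPT(w).

A search tree for w gives a strategy that costs no more. Conversely, a strategy cannot identify i before querying i or zᵢ. Replace each query to zᵢ by a query to i, and omit redundant queries. This gives a search tree for w that costs no more. So Theorem 1 and Corollary 2 transfer to that model, with nonnegative weights.

## 3. From formulas to stack programs

A *stack program* acts on a stack of bits and a register r∈[2Q]. It has four kinds of instructions.

- A **soft step** (f,ψ,g) changes r to any r′∈[2Q], at cost f(r)+ψ(r′−r)+g(r′). All three functions are integer-valued, and ψ is convex.
- A **hard step** is given by a nondecreasing partial map φ and requires r′=φ(r). We also allow its reverse, which requires r=φ(r′).
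- A **push** writes r=bQ+j with j∈[Q], pushes the bit b, and sets r to j.
- A **pop** requires r<Q, pops a bit b, and sets r to bQ+r.

Only soft steps have a cost. The time reversal of any instruction is again an instruction.

A program is a sequence of instructions in which pushes and pops are well nested. A *block* runs from a push to its matching pop. We require that the top level and each block directly contain at most 10 items, where an item is a step or a block. A *run* starts and ends with an empty stack and r=0.

**Proposition 5.** A Formula-Pair instance can be turned into a stack program that has a run of cost at most 0 if and only if a satisfying pair exists. The program has O(L) instructions, nesting depth L, parameter Q=O(Sm), and function values of magnitude O(Q(6S)^L). Here S=d+1 in general and S=2 for OV.

The rest of this section proves the proposition.

### An order-preserving automaton

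Move all negations in Φ to the leaves. Replace each a∈𝒜 by the d-bit string marking the leaves that are true literals of a, and do the same for ℬ. The question becomes whether F(a∨b)=1 for some pair, where F is a monotone read-once formula on d variables. For OV, complement all vectors and let F be their conjunction.

Repeating elements if necessary, assume m=2^μ and write ℬ={B₀,…,B_{m−1}}. Then L=μ+d.

The formula F is computed by a layered automaton with these properties:

- each layer is linearly ordered and has at most S states;
- the first layer has one state, and the last is {0<1};
- for each input bit, the transition map is nondecreasing.

This is the usual series-parallel construction. A single variable is immediate. For G∧H, run the automaton for G and attach the automaton for H to its final state 1. Carry G's final state 0 along as an additional bottom state, which goes to 0 at the end. For G∨H, use a top state symmetrically. The width is at most d+1, and it is 2 for a left-nested conjunction.

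Number each layer from 0, and pad it to [S] by copying the transitions of its top state. Write δᵢ(y,b) for the transition on the i-th input bit. Put Q=Sm. For b∈{0,1}, define maps φ_{t,b}:[Q]→[Q] by

$$\varphi_{t,b}(j)=\min(2j+Sb,\;Q-1)\qquad(1\le t\le\mu),$$

$$\varphi_{\mu+i,b}(Sk+y)=Sk+\delta_i\bigl(y,\;b\vee B_k[i]\bigr)\qquad(1\le i\le d,\ k\in[m],\ y\in[S]).$$

These maps are nondecreasing and 2S-Lipschitz. Let γ(Sk+y) be 0 if y=1, and 1 otherwise. Suppose we start at 0, read the μ bits of an index k, and then read a string a. The final state has γ=0 exactly when F(a∨B_k)=1.

### The program

For j,j′∈[Q] and b∈{0,1}, there is a soft step that moves from j to bQ+j′ at cost

$$|j'-j|+(1-2b)\,j.\tag{2}$$

Indeed, the convex function ψ(Δ)=|Δ|+|Δ−Q| satisfies

$$\psi(bQ+j'-j)=|j'-j|+Q+(1-2b)(j-j').$$

So we take f=0 and g(bQ+j′)=(1−2b)j′−Q. The second summand of (2) is the unwanted term.

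Let κ_t=2(6S)^{L−t}. Let 𝒜ᵢ be the set of length-i suffixes of strings in 𝒜, and let rankᵢ be lexicographic rank in 𝒜ᵢ, starting from 0. Define an instruction sequence Π:

1. For t=1,…,L: perform the soft step (2) scaled by κ_t, then the hard step bQ+j′ ↦ bQ+φ_{t,b}(j′), then a push.
2. Perform a soft step that charges γ(r) and allows any new register value.
3. For i=1,…,d: pop, then perform the hard step bQ+rank_{i−1}(σ) ↦ rankᵢ(bσ), defined for bσ∈𝒜ᵢ.

All these hard steps are nondecreasing. Phase 3 can be completed exactly when it starts with r=0 and the last d pushed bits form a string a∈𝒜. It ends with rank_d(a) in the register.

Define a mirrored sequence Π̄ by making four changes to Π:

- Begin with the hard step 0 ↦ Q−1.
- Replace each φ_{t,b}(j) by Q−1−φ_{t,b}(Q−1−j), which is also nondecreasing.
- Subtract (1−2b)(Q−1) from (2), which changes only g.
- Charge nothing in phase 2.

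The program is Π followed by the time reversal of Π̄. It performs L pushes, d pops, d pushes and L pops, in that order. No level has more than 9 items.

### Correctness

A run consists of executions of Π and Π̄ that end in the same configuration. Both executions therefore push the same string b₁…b_L: the first μ bits remain on the stack, and the last d bits form the element of 𝒜 whose rank is in the register.

In Π, let j′_t be the value chosen in the t-th soft step, and let j_t be the register after the t-th push. Let k′_t and k_t be Q−1 minus the corresponding values in Π̄. Then

$$j_0=k_0=0,\qquad j_t=\varphi_{t,b_t}(j'_t),\qquad k_t=\varphi_{t,b_t}(k'_t).$$

Put err_t=|j′_t−j_{t−1}|+|k′_t−k_{t−1}|. The cost of the run is

$$\gamma(j_L)+\sum_{t=1}^L\kappa_t\Bigl(\mathrm{err}_t+(1-2b_t)(j_{t-1}-k_{t-1})\Bigr).$$

The Lipschitz bound gives |j_{t−1}−k_{t−1}| ≤ Σ_{i<t}(2S)^{t−i} errᵢ. Since κ_t(2S)^{t−i}=κᵢ3^{−(t−i)}, the cost is at least

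$$\gamma(j_L)+\tfrac12\sum_t\kappa_t\,\mathrm{err}_t.$$

So a run of cost at most 0 has no errors and has γ(j_L)=0. It therefore describes a satisfying pair. Conversely, a satisfying pair gives an error-free run of cost 0. ∎

## 4. From stack programs to counter programs

Let M be the least power of two such that

$$M\ge256\,Q\quad\text{and}\quad M\ge256\,D^2,\qquad\text{where } D:=12+\log M+8L.$$

Then M=O(Q+L²). Put P=16M.

A *counter program* acts on one integer z, which must be 0 at the start and at the end. It has three kinds of operations.

- A **table** f requires z mod P∈[M] and charges f(z mod P).
- A **move** ψ, with ψ convex, adds any integer Δ∈[−M,M] to z and charges ψ(Δ).
- A **block** multiplies z by 256 and executes a sequence of exactly 80 operations. It then requires that 256 divides z, and divides z by 256.

The top level has exactly 128 operations. Every block is immediately preceded by a table.

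**Lemma 6.** The program of Proposition 5 can be turned into a counter program that has a run of cost at most 0 if and only if the stack program does. It has O(L) operations, nesting depth L, and integer costs of O(L log S) bits.

*Proof.* Write z=PY+r, where r∈[M] is the register and the base-256 digits of Y are the stack bits. Implement a soft step (f,ψ,g) as table f, move ψ, table g. Both residues lie in [M] and |Δ|≤M, so Δ=r′−r and Y is unchanged.

Implement a push in three parts:

1. Perform the hard step bQ+j ↦ bM/16+j.
2. Enter a block. The counter becomes P(256Y+b)+256j, and 256j<M.
3. Perform the hard step 256j ↦ j, for j∈[Q].

Implement a pop by the reverse sequence.

Next we replace hard steps by penalties, using the dual potentials of one-dimensional optimal transport. Let φ be a nondecreasing partial map on [M]. Let t(y) be the least r in its domain with φ(r)≥y, or M if there is none. Define G(0)=0 and G(y)−G(y−1)=2t(y)−1.

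For r in the domain, the function y ↦ G(y)−2ry has increments 2(t(y)−r)−1. These are at most −1 for y≤φ(r), and at least 1 afterwards. So its unique minimum is at φ(r). Let R(r) be minus this minimum, and let R(r)=3M²+1 outside the domain. Then

$$R(r)+G(r')-2rr'=(R(r)-r^2)+(r'-r)^2+(G(r')-r'^2)$$

has the form of a soft step. It equals 0 if r′=φ(r), and is at least 1 otherwise. Exchanging r and r′ handles reversed hard steps.

Multiply these penalties by Z, where Z is one more than the sum of the largest absolute costs of the original soft steps. For those steps, extend ψ linearly outside [−2Q,2Q]. Also extend f and g so that any transition involving a value outside [2Q] costs at least Z. A run that incurs any penalty now has positive cost, and the other runs correspond to runs of the stack program.

Each block contains at most 10·7+6=76 operations. Pad each block and the top level with zero tables at the end. ∎

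## 5. From counter programs to tilings

We now list a sequence of tiles with allowed lengths. A *rigid* tile k has one allowed length v_k. A *flexible* tile has two, v_k and 2v_k.

Operations at nesting depth t use the unit u=256^{−t}/(128P). Put

$$\theta=\frac38\cdot\frac{255}{256}\cdot\frac1{4M}<\frac1{10M}.$$

The operations become the following lists of tiles.

- A **table** is 16M rigid tiles of length u.
- A **move** is 4M flexible tiles with lengths u/2 or u, followed by 13M rigid tiles of length u.
- A **block** is a *down ramp*, then its *interior* (the tiles of its 80 operations), then an *up ramp*, then 3M rigid tiles of length u.

The down ramp consists of 4M cells of length u. Cell i, for 1≤i≤4M, is cut into equal rigid tiles. Their length v is the power of two satisfying

$$\tfrac38v\le\bigl(\tfrac38-i\theta\bigr)u<\tfrac34v.\tag{3}$$

Thus u/256 ≤ v ≤ u/2. The up ramp is the mirror image of the down ramp.

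There are N=O(ML) tiles in total, and every v_k is at least 2^{−D}.

Give each operation the *nominal length* Pu. This is consistent: a block's interior has nominal length 80Pu/256=5Mu, and 4+5+4+3=16. The top level has nominal length 1. Every operation nominally starts at a multiple of its own Pu, because a ramp has length 64·P(u/256).

By induction from the innermost blocks, any choice of allowed lengths, whether aligned or not, has the following property:

> **(4)** Each operation has length in [15Mu,17Mu], and the interior of each block has length in [4Mu,6Mu].

Call a tiling with N tiles *legal* if every tile has an allowed length. In a legal tiling every operation starts and ends at a multiple of its unit. This holds because each operation ends with a tile of length u, and each down ramp has length a multiple of u.

At an operation boundary, define

$$z=(\text{actual position}-\text{nominal position})/u.$$

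A table leaves z unchanged. A move with j long tiles adds the integer j/2−M∈[−M,M]. Entering a block's interior multiplies z by 256, and leaving it divides z by 256. An operation starting at position Xu has X≡z (mod P).

Call a legal tiling *faithful* if X mod P∈[M] at every table. A faithful tiling therefore defines a run.

Conversely, every run comes from a faithful tiling. For a move by Δ, make its first 2(Δ+M) flexible tiles long and the rest short. All tiles are then aligned, and the total length is 1. Call this the *canonical* tiling of the run. The run in which every move is zero shows that faithful tilings exist.

### Reading the counter

Consider a table starting at Xu in a legal tiling. The key after its i-th tile has depth log(1/u)−ν(X+i). So ν(X+i) is an affine function of a key depth. Likewise, the indicator that a flexible tile is long is an affine function of its depth. The next two lemmas define affine functions of the depths through these expressions.

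**Lemma 7.** There is an integer affine function cost₂ of the depths that is 0 on faithful tilings and at least 1 on all other legal tilings.

*Proof.* Sum over all tables the quantity

$$\sum_{i=1}^{15M}\nu(X+i)-\nu\bigl((15M)!\bigr)=\nu\binom{X+15M}{15M}.$$

By Kummer's theorem, this is the number of carries when X and 15M are added in binary. It vanishes exactly when the four bits of X with values M, 2M, 4M and 8M are zero. That is equivalent to X mod P∈[M]. ∎

**Lemma 8.** There is an affine function cost₃ of the depths, with half-integer coefficients, that on every faithful tiling is at least the cost of the corresponding run. Equality holds on canonical tilings.

*Proof.* Consider a table f, and let r=X mod P∈[M]. For i∈[M], the difference

$$\nu(X+2M-i)-\nu(X+M-i)$$

is 1 if i=r. If i≠r, it is 0, since both terms equal ν(r−i). Multiplying by f(i) and summing over i gives f(r).

For a move ψ, charge the constant ψ(−M). For 1≤i≤2M, charge each of the flexible tiles 2i−1 and 2i the amount (ψ(i−M)−ψ(i−M−1))/2 if it is long. By convexity these amounts are nondecreasing in i. So if 2(Δ+M) tiles are long, the total charge is at least ψ(Δ), with equality when they are the first ones.

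Let cost₃ be the sum over all tables and moves. ∎

## 6. Weights that force the tile lengths

**Proposition 9.** There are positive weights p,q, all integer multiples of 2^{−O(D)}, with the following properties:

- they satisfy the hypothesis of Lemma 4;
- every tiling minimizing (1) is legal;
- every faithful tiling minimizes (1).

To use Lemma 4, the key weights must follow the local scale. But each change in key weight introduces a cost that depends on the binary digits of the current position. The ramps average this cost, and we compute the average exactly.

### 6.1 The weights

Let p₀ be 3/8 times the top-level unit. Define

- p_k=p_{k−1}−θv_k if tile k is in a down ramp;
- p_k=p_{k−1}+θv_k if tile k is in an up ramp;
- p_k=p_{k−1} otherwise.

The values p₀ and p_N are auxiliary. Outside the ramps, p_k=3u/8 for the current unit u. By (3) and 256θ≤1/32, every rigid tile satisfies

$$\tfrac{12}{32}v_k\le p_{k-1},\,p_k\le\tfrac{25}{32}v_k.$$

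Let λ_k=1−θ·(the number of block interiors containing tile k). Then λ_k∈[31/32,1]. Set

$$q_k=\tfrac5{32}v_k\ \text{ for rigid tiles},\qquad q_k=\lambda_kv_k-p_k\ \text{ for flexible tiles}.$$

For a flexible tile, v_k=u/2 and p_k=3u/8, so 0<q_k≤u/8. Hence the hypothesis of Lemma 4 holds for both kinds of tile.

Writing t_k=p_k+q_k, we have

$$\tfrac{17}{32}v_k\le t_k\le\tfrac{30}{32}v_k\ \text{ (rigid)},\qquad t_k=\lambda_kv_k\ \text{ (flexible)}.\tag{5}$$

Let cost₁ denote (1) with these weights.

### 6.2 Decomposing the cost

Let s(x) be the number of ones in the finite binary expansion of x, and put e_N=0. Adding 2^{−d_k} to x_{k−1} clears d_k−e_k ones and creates one. Hence

$$e_k=d_k-1+s(x_k)-s(x_{k-1}).$$

Summation by parts gives, for every tiling,

$$\mathrm{cost}_1=\text{const}+\sum_kt_kd_k+\sum_k(p_{k-1}-p_k)\,s(x_{k-1}).$$

For each block B define

$$E_B=\sum_{k\in\text{down ramp}}v_k\,s(x_{k-1})-\sum_{k\in\text{up ramp}}v_k\,s(x_{k-1})+\sum_{k\in\text{interior}}2^{-d_k}.$$

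Let h_k(j)=t_kj+λ_k2^{−j}, and let ξ_k=h_k(d_k)−min_{j∈ℤ}h_k(j). Since Σ2^{−d_k}=1, we obtain

$$\mathrm{cost}_1=c_1+\sum_k\xi_k+\theta\sum_BE_B,\tag{6}$$

where c₁ does not depend on the tiling.

Write v_k=2^{−ℓ_k}, so that 1≤ℓ_k≤D. Put η_k=(d_k+ℓ_k)(v_k+2^{−d_k}).

**Lemma 10.** If tile k has an allowed length, then ξ_k=0. Otherwise η_k≤256Dξ_k.

*Proof.* We have h_k(j+1)−h_k(j)=t_k−λ_k2^{−j−1}. By (5), this increment is

- at least v_k/32 when j≥ℓ_k;
- at most −2^{−j}/64 when 2^{−j} exceeds every allowed length;
- zero when the tile is flexible and j=ℓ_k−1.

So the allowed lengths are exactly the minimizers.

If d_k>ℓ_k, then ξ_k≥(d_k−ℓ_k)v_k/32, while η_k≤6D(d_k−ℓ_k)v_k. If the tile is too long, then ξ_k≥2^{−d_k}/64, while η_k≤4D·2^{−d_k}. ∎

### 6.3 The ramps

We use the Takagi function τ(x)=Σ_{j≥0} dist(x,2^{−j}ℤ), whose connection with digit sums is classical (see [Lg]). Let s_h(i) be the number of ones in i mod 2^h. For ρ=2^{−h} and every real x,

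$$\tau(x+\rho)-\tau(x)=\int_0^\rho\Bigl(h-2s_h\bigl(\lfloor(x+y)/\rho\rfloor\bigr)\Bigr)\,dy.\tag{7}$$

Indeed, the summands with j≥h have period ρ. A summand with j<h has slope +1 or −1 according as binary digit j+1 is 0 or 1.

Two consequences of (7) are

$$|\tau(x+2^{-h})-\tau(x)|\le h2^{-h},\tag{8}$$

$$\tau(x_k)-\tau(x_{k-1})=2^{-d_k}\bigl(d_k-2s(x_{k-1})\bigr).\tag{9}$$

**Lemma 11.** Let ρ=2^{−h} with h≥2, and suppose 2ρ≤c−a≤5ρ/2. Then

$$J(a,c):=\tfrac12\bigl[\tau(c+\rho)-\tau(c)-\tau(a+\rho)+\tau(a)\bigr]+(c-a-\rho)\ \ge\ 0.$$

Equality holds if a mod 4ρ∈[0,ρ/4).

*Proof.* Let α=⌊(a+y)/ρ⌋ and β=⌊(c+y)/ρ⌋. By (7) and the identity ∫₀^ρ⌊(x+y)/ρ⌋dy=x,

$$J(a,c)=\int_0^\rho\Bigl[(\beta-\alpha-1)-\bigl(s_h(\beta)-s_h(\alpha)\bigr)\Bigr]dy.$$

The difference β−α is 2 or 3, so it has exactly β−α−1 ones. Digit sums are subadditive, so the integrand is nonnegative.

Under the additional hypothesis there is an integer i with α∈{4i,4i+1} and β∈{4i+2,4i+3}. The integrand vanishes in all four cases. ∎

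**Lemma 12.** For any tiling and block B, let η(B) be the sum of η_k over the tiles of B, including nested ones, whose lengths are not allowed. Then E_B≥−4η(B). If the tiling is faithful, then E_B=0.

*Proof.* Let u be the block's unit and ρ=4Mu. Suppose the down ramp actually occupies [a,a′) and the up ramp occupies [c,c′).

By (9), a ramp tile of allowed length satisfies

$$v_k\,s(x_{k-1})=\tfrac12\bigl[\ell_kv_k-\tau(x_k)+\tau(x_{k-1})\bigr].$$

For any other ramp tile, the two sides differ by at most η_k, by (8) and s(x_{k−1})≤d_k. The terms ℓ_kv_k cancel between the two ramps. So E_B is within η(B) of

$$\tfrac12\bigl[\tau(c')-\tau(c)-\tau(a')+\tau(a)\bigr]+(c-a').\tag{10}$$

Keep a fixed, and replace each disallowed length 2^{−d_k} in B by v_k, one at a time. Each replacement shifts some of a′, c, c′ by v_k−2^{−d_k}. Applying (8) twice shows that each corresponding value of τ changes by at most η_k. The difference c−a′ also changes by at most η_k. In total, (10) changes by at most (5/2)η(B).

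Afterwards both ramps have length ρ. By (4), the interior has length in [ρ,3ρ/2]. Thus (10) has become J(a,c̃) for some c̃ to which Lemma 11 applies. This proves the inequality.

In a faithful tiling, E_B=J(a,c) exactly. The block is preceded by a table, so (a/u) mod P∈[M]. Since Pu=4ρ and Mu=ρ/4, the equality case of Lemma 11 applies. ∎

*Proof of Proposition 9.* Each tile belongs to at most D blocks. By (6) and Lemmas 10 and 12,

$$\mathrm{cost}_1\ \ge\ c_1+(1-1024\,\theta D^2)\sum_k\xi_k\ \ge\ c_1+\tfrac12\sum_k\xi_k,$$

where we used θ<1/(10M) and M≥256D². So every tiling costs at least c₁, and every illegal tiling costs more. Faithful tilings exist and cost exactly c₁. ∎

## 7. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Consider the following affine function of the depths:

$$\Psi=K_1(\mathrm{cost}_1-c_1)+K_2\,\mathrm{cost}_2+2\,\mathrm{cost}_3.$$

The constant c₁ is computed by evaluating cost₁ on the canonical tiling of the all-zero run. All depths are at most N, so the following choices can be made from explicit bounds.

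1. Choose an integer K₂ larger than |2cost₃| on all tilings.
2. Let Ψ′=K₂cost₂+2cost₃. Choose an integer Γ larger than |Ψ′| on all tilings, and larger than four times the magnitude of every coefficient of Ψ′.
3. Let K₁ be Γ times a common denominator 2^{O(D)} of the weights in Proposition 9.

If a tiling does not minimize cost₁, the first term of Ψ is at least Γ, so Ψ>0. If it minimizes cost₁, it is legal. If such a tiling is not faithful, then cost₂≥1, and again Ψ>0. On faithful tilings, Ψ=2cost₃.

By Lemmas 8 and 6 and Proposition 5, min Ψ≤0 if and only if a satisfying pair exists.

Up to a known constant, Ψ has the form (1) with integer weights. In K₁cost₁, every weight is at least Γ, as is every difference p−2q between a key and an adjacent gap. Adding Ψ′ changes each weight by less than Γ/4. So the weights remain positive and satisfy the hypothesis of Lemma 4, which gives w and K.

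There are 2N−1=O(L(Sm+L²)) keys, and all numbers have O(L log S) bits. Every step of the construction takes time m·poly(L). Taking S=d+1 or S=2 gives the two claims. ∎

*Proof of Corollary 2.* Item 1 is immediate from Theorem 1.

For item 2, use Williams's split-and-list reduction [W]. Let 𝒜 and ℬ be the assignments to the two halves of the variables, so m=2^{⌈N/2⌉}. Under the hypothesis of the corollary's final statement, the same reduction decides satisfiability of polynomial-size formulas in time O(2^N/N^c) for every c.

The lower bounds now follow from two known implications, which underlie [AHVW, Corollaries 1 and 2]:

- A 2^{(1−Ω(1))N}-time satisfiability algorithm for formulas of size 2^{o(N)} implies that E^NP has no non-uniform formulas of that size.
- An O(2^N/N^c)-time satisfiability algorithm for polynomial-size formulas, for every c, implies that NTIME[2^{O(N)}] is not in non-uniform NC¹. ∎

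## 8. Proof of Theorem 3

The *density* of a matrix A at (i,j) is

$$A(i,j+1)+A(i+1,j)-A(i,j)-A(i+1,j+1).$$

The matrix is *Monge* if all its densities are nonnegative. Its *condensed representation* lists its first row, its first column and its nonzero densities. We use the following results, which build on work of Tiskin and Russo.

**Fact (see Gawrychowski, Gorbachev and Kociumaka [GGK]).** Consider Monge matrices with dimensions at most N and at most σ nonzero densities, given in condensed form.

- The min-plus product of two such matrices is Monge, and its condensed form can be computed in O(N+σ log(2+σ)) time.
- After preprocessing in the same time, any entry of such a matrix can be read in O(log(2+σ)) time.

We use the notation of (1), with N=n+1.

### Height

In an optimal tree, let x be an internal node with grandparent z. A single or double rotation raises everything in x's subtree by at least one level. It lowers only z and z's other subtree, each by one level. By optimality, x's subtree has at most half the weight of z's subtree. This gives a standard bound (see [HLM] for sharper ones):

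> **(11)** The subtree of an internal node at depth 2i+1 has at most a 2^{−i} fraction of the total weight.

For integer weights of total W≥1, subtrees of weight zero may be balanced. Hence some optimal tree has height at most H=2⌊log W⌋+2+⌈log N⌉.

### Part 1

For leaves i≤j, let w(i,j) be the total weight of leaves i,…,j and the keys between them. Let c(i,j) be the optimal cost for this range, with c(i,i)=0.

Put ω_k=q_k+p_k+q_{k+1} and Ω(i,j)=Σ_{i≤k<j}ω_k. Define C₀(i,j)=H·Ω(i,j). For h≥1, define C_h(i,i)=0 and

$$C_h(i,j)=w(i,j)+\min_{i\le k<j}\bigl[C_{h-1}(i,k)+C_{h-1}(k+1,j)\bigr]\qquad(i<j).$$

Balanced trees show that C₀≥c, so C_h≥c for all h. Also, C_h(i,j) is at most the cost of any tree of height at most h for that range. Therefore C_H(1,N)=c(1,N). By induction, for h≤H,

$$0\le C_h(i,j)\le(H+h)\,\Omega(i,j)\le4HW.$$

Extend each C_h below the diagonal by C_h(i,j)=(4HW+1)(i−j).

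Let A_h be the min-plus product of C_{h−1} without its last column and C_{h−1} without its first row. For i<j, a term with k outside [i,j) exceeds 4HW, while every term with k inside is at most 4HW. So C_h(i,j)=w(i,j)+A_h(i,j) for i<j.

The matrix C₀ is Monge, since its only nonzero densities are on the diagonal and are positive. Inductively, C_h is Monge. Consider its density at (i,j).

- If j≥i+2, it equals the density of A_h, because w(i,j) is a function of i plus a function of j.
- If j=i+1, it is at least w(i,i+2)+min(ωᵢ,ω_{i+1})−ωᵢ−ω_{i+1}. This equals min(ωᵢ,ω_{i+1})−q_{i+1}≥0.
- If j=i, it is positive.
- If j<i, it is zero.

The densities with j>i are nonnegative integers. Their sum telescopes to

$$C_h(1,N)-\sum_iC_h(i,i+1)\le4HW.$$

Thus C_h has at most 4HW+N nonzero densities.

To obtain the condensed form of C_h, compute A_h using the Fact and keep its densities with j≥i+2. The remaining O(N) values are found by entry queries. Each of the H rounds takes O((N+HW) log(N+W)) time, which gives the claimed bound.

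To recover a tree, start at (H,1,N), scan for a minimizing k, and recurse. At level 0, use a balanced tree. This makes O(N) entry queries per level and yields a tree of cost at most C_H(1,N).

### Part 2

Let i=⌈log(2N⌈log N⌉/ε)⌉. In an optimal tree, balance every subtree rooted at an internal node of depth 2i+1. There are at most N such subtrees, so by (11) the cost increases by at most ε/2. The resulting tree T′ has height at most h′=2i+⌈log N⌉.

Let K=⌈4Nh′/ε⌉. Multiply all probabilities by K, round them up, and use part 1 to compute an optimal tree T for the rounded weights. Then

$$K\,\mathrm{cost}(T)\le\mathrm{cost}_{\rm rounded}(T)\le\mathrm{cost}_{\rm rounded}(T')\le K\,\mathrm{cost}(T')+2Nh'.$$

Hence cost(T)≤OPT+ε. The rounded weights total at most K+2N=O((n/ε) log(n/ε)), which gives the running time. ∎
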